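# Exact Planar Distance Oracles with Near-Linear Space and Polylogarithmic Query Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every weighted planar digraph without negative cycles has an exact distance oracle with $O(n\log^3 n)$ space and $O(\log^4 n)$ query time. For undirected planar graphs the bounds are $O(n\log^2 n)$ and $O(\log^2 n)$. This answers the main open question of Long and Pettie, who asked whether $\tilde O(n)$ space and $\tilde O(1)$ query time can be achieved simultaneously.

## 1. Introduction

### Previous results

Charalampopoulos, Gawrychowski, Mozes and Weimann [1] gave the first exact planar distance oracle with $n^{1+o(1)}$ space and $n^{o(1)}$ query time. Long and Pettie [2] improved the tradeoff to

$$
O(m\kappa\, n^{1+1/m+1/\kappa})\ \text{space},\qquad O(2^m\kappa\log^2 n\log\log n)\ \text{query time}, \tag{1}
$$

for parameters $m,\kappa\ge1$. The joint journal version [3] also achieves $\log^{1+o(1)}n$ query time with $n^{4/3+o(1)}$ space. Mozes and Prigan [4] reduced the construction time of the almost-linear-size oracles in (1) from $n^{3/2+o(1)}$ to $n^{1+o(1)}$.

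To my knowledge, (1) remains the best tradeoff for almost-linear space, even for weighted undirected graphs. With polylogarithmic query time, its space bound is $n^{1+\Omega(1/\log\log n)}$. With $\tilde O(n)$ space, its query bound is $n^{\Omega(1/\log\log n)}$.

### New result

**Theorem 1.** Let $G$ be an $n$-vertex planar digraph with real arc lengths and no negative cycle.

1. $G$ has an exact distance oracle with $O(n\log^3 n)$ space and $O(\log^4 n)$ worst-case query time.
2. If $G$ is undirected with nonnegative lengths, it has one with $O(n\log^2 n)$ space and $O(\log^2 n)$ worst-case query time.

Both oracles can be constructed deterministically in polynomial time.

| Oracle | Space | Query time |
|---|---|---|
| [2, 3, 4] | $n^{1+o(1)}$ | $\log^{2+o(1)}n$ |
| [2, 3, 4] | $n\log^{2+o(1)}n$ | $n^{o(1)}$ |
| **New, directed** | $O(n\log^3n)$ | $O(\log^4n)$ |
| **New, undirected** | $O(n\log^2n)$ | $O(\log^2n)$ |

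The best product of space and query time drops from $n\,2^{\Theta(\sqrt{\log n})}$ to $n\log^{O(1)}n$. The undirected oracle dominates every point of (1). The directed oracle does not dominate the two extreme points in both coordinates. I do not match the construction time of [4].

As usual, space is counted in words, each holding an index or a length. Lengths are only added, subtracted and compared.

### Approach and credits

The factor $2^m$ in (1) arises because each recursive call can spawn two more. Our search keeps only two candidates in total at each level. Its main tool is a constant-time test that either discards half of a candidate interval or discards all other candidates (Section 2). Applied to shortest-path separators, this settles the undirected case (Sections 3 and 4). A directed shortest path can cross such a separator many times. Section 5 handles this with a discrete Legendre-type transform.

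Three-way elimination is inspired by point location with trichromatic faces [5]. The grouping of vertices in Section 3 comes from multiple-source shortest paths [6, 7]. Unimodality of distance differences is a form of the non-alternation property of Li and Parter [8] and the pseudoline property of Zheng and Prigan [9]. We also use shortest-path separators [10, 11] and the Monge property [12]. Apart from standard reductions and the separator lemma, everything needed is proved below.

## 2. Searching two unimodal families

This section does not involve graphs.

Place the positions $1,\dots,k$ on a cycle, with $k\ge2$. A vector $g$ is **unimodal** if there are no four positions $s_1,s_2,s_3,s_4$ in cyclic order with

$$\max(g(s_1),g(s_3))<\min(g(s_2),g(s_4)).$$

We often use the following consequence.

**(U)** If a cyclic interval has an interior value strictly above both endpoint values, then all values outside its interior are at most the larger endpoint value. Symmetrically, an interior value strictly below both forces all outside values to be at least the smaller endpoint value.

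A finite family of vectors is **unimodal** if the difference of any two members is unimodal.

The **interval tree** has root $[1,k]$. A node $J=[l,r]$ with $r-l\ge2$ has children $[l,m]$ and $[m,r]$, where $m=\lfloor(l+r)/2\rfloor$. Distinct nodes of the same depth share no step $(s,s+1)$. An internal node defines three sectors, indexed modulo 3:

$$X_1=[l,m],\qquad X_2=[m,r],\qquad X_0=[r,k]\cup[1,l].$$

The **pattern** of a vector on $J$ is its restriction to $J$, modulo additive constants. Write $X\le_g X'$ if $\max_X g\le\min_{X'}g$.

### 2.1 Three orders on patterns

Fix an internal node $J$ and a vector $g$ that is not constant on $J$. For $i=1,2$, let $\varphi_i$ and $\lambda_i$ be the signs of the first and last nonzero increments $g(s+1)-g(s)$ within $X_i$. Both are $0$ if $g$ is constant on $X_i$. Define $\sigma_j(g)$ as the sign of the first nonzero entry of the corresponding list:

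$$
\begin{aligned}
\sigma_1&:\quad g(m)-g(l),\quad -\varphi_1,\quad \varphi_2;\\
\sigma_2&:\quad g(r)-g(m),\quad -\lambda_2,\quad \lambda_1;\\
\sigma_0&:\quad g(l)-g(r),\quad \varphi_1,\quad \lambda_2.
\end{aligned}
$$

Each $\sigma_j$ is the lexicographic sign of a linear image of $g$ that vanishes exactly when $g$ is constant on $J$. Thus declaring $f'<_j f$ when $\sigma_j(f-f')=+$ defines a total order on patterns.

**Lemma 2.** Let $g$ be unimodal and not constant on $J$. If $\sigma_j(g)=\sigma_{j+1}(g)=+$, then $X_j\le_g X_{j+1}$. If both signs are $-$, then $X_{j+1}\le_g X_j$.

*Proof.* The second statement follows from the first by negating $g$. There are three cases.

*Case $\sigma_1=\sigma_2=+$.* Normalize $g(m)=0$, so $g(l)\le0\le g(r)$.

Suppose $g(s)>0$ for some $s\in X_1$. By (U), $g\le0$ on $X_2$, so $g(r)=0$. If $g$ were not constant on $X_2$, we would have $\lambda_2=+$ and $\sigma_2=-$. So it is constant there, and $\lambda_1=\sigma_2=+$. Hence $g(s')<0$ for some $s<s'<m$. Applying (U) to $[s,m]$ gives $g\ge0$ on $[l,s]$. Then $g(l)=0$ and $\varphi_1=+$, so $\sigma_1=-$, a contradiction.

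Thus $g\le0$ on $X_1$. Reversing the positions and negating $g$ exchanges $X_1$ with $X_2$ and $\sigma_1$ with $\sigma_2$. The same argument therefore gives $g\ge0$ on $X_2$.

*Case $\sigma_2=\sigma_0=+$.* Normalize $g(r)=0$, so $g(m)\le0\le g(l)$.

Suppose $g$ is positive somewhere on $X_2$. By (U), $g\le0$ on $X_1$, so $g(l)=0$. If $g$ is not constant on $X_1$, then $\sigma_0=\varphi_1=-$. If it is constant, then $\sigma_0=\lambda_2=-\sigma_2$. Both are contradictions, so $g\le0$ on $X_2$.

Suppose $g$ is negative somewhere on $X_0$. By (U), $g\ge0$ on $J$, so $g=0$ on $X_2$. Then $\sigma_2=\lambda_1=-$, a contradiction.

*Case $\sigma_0=\sigma_1=+$.* Normalize $g(l)=0$, so $g(r)\le0\le g(m)$.

Suppose $g(s)<0$ for some $s\in X_1$. By (U), $g(r)=0$, so $\varphi_1=\sigma_0=+$. Hence $g(s')>0$ for some $l<s'<s$. Also $g(m)>0$, since otherwise $\sigma_1=-\varphi_1=-$. Now $l,s',s,m$ violate unimodality. So $g\ge0$ on $X_1$.

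Suppose $g$ is positive somewhere on $X_0$. By (U), $g\le0$ on $J$, so $g=0$ on $X_1$. Then $\sigma_1=\varphi_2=-$, a contradiction. ∎

The **label** at $J$ of a family member is the triple of ranks of its pattern, among the family's patterns, in the orders $<_0,<_1,<_2$.

### 2.2 Elimination with one side fixed

An *option* consists of a position $s$, a weight $D$ and a distinct identifier. Its cost under a vector $f$ is $f(s)+D$. Ties are broken by identifier.

**Lemma 3.** Fix a unimodal family, an internal node $J$, and three nonempty sets of options, the $i$-th having its positions in $X_i$. There is an $O(1)$-word structure that, given only the label of a member $f$, returns in $O(1)$ time the index of a set that does not contain the cheapest option under $f$.

*Proof.* Each member ranks the three sets by their cheapest options, from best to worst. Every ranking has the form $(j-1,j,j+1)$ or $(j+1,j,j-1)$. For each ranking that occurs, store it with the label of one *reference* member having that ranking. Choose a $<_j$-smallest such member for the first form and a $<_j$-largest one for the second.

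Given the label of $f$, compare it with the label of each reference $y$. Put $g=f-y$. If the labels differ, we learn all three signs $\sigma_j(g)$, and Lemma 2 supplies a relation $X_b\le_g X_a$. If the labels agree, both $X_1\le_gX_2$ and $X_2\le_gX_1$ hold. As soon as we obtain a relation $X_b\le_gX_a$ with $b$ preceding $a$ in the ranking of $y$, return $a$.

This answer is correct. The best option of set $b$ beats all of set $a$ under $y$. In passing to $f$, its cost increases by no more than the cost of any option in set $a$.

It remains to show that some reference gives an answer. Suppose $f$ has ranking $(j-1,j,j+1)$, and let $y$ be the reference for this ranking. If the labels agree, one of the two relations applies. Otherwise $\sigma_j(g)=+$, and one of the following holds:

- $\sigma_{j-1}(g)=+$, giving $X_{j-1}\le_gX_j$;
- $\sigma_{j+1}(g)=+$, giving $X_j\le_gX_{j+1}$;
- $\sigma_{j+1}(g)=\sigma_{j-1}(g)=-$, giving $X_{j-1}\le_gX_{j+1}$.

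Each gives an answer. The reversed ranking is symmetric. ∎

### 2.3 Elimination with both sides varying

A **class system** for a family $(p_u)_{u\in U}$ assigns a partition of $U$ to each tree node $J$, such that:

- members of a class have the same pattern on $J$;
- each class at $J$ lies within one class at each child of $J$.

Its **size** is the total number of classes over all nodes.

The system **has apexes** if each class $A$ at $J=[l,r]$ has a vector $p_A$ with the class's pattern on $J$ such that

$$p_A(s)-p_A(l)\ \ge\ p_u(s)-p_u(l)\qquad\text{for all }u\in A,\ s\in[1,k],$$

and the family together with all these vectors is unimodal.

For the rest of this section, $(p_u)_{u\in U}$ and $(q_v)_{v\in V}$ are unimodal families with class systems, and the first system has apexes. Let $N$ be $|U|+|V|$ plus the sizes of the two systems.

An **item** is a triple $(x,y,D)$ with a distinct identifier. Its cost under vectors $(p,q)$ is $p(x)+D+q(y)$. Ties are broken by identifier.

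**Lemma 4 (key lemma).** Fix an internal node $J$ and disjoint item sets $E_0,E_1,E_2$, where items of $E_i$ have $x,y\in X_i$. Storing $O(1)$ words per class at $J$ suffices for the following query. Given the classes $A\ni u$ and $B\ni v$, return in $O(1)$ time an index $i$ such that $E_i$ does not contain the cheapest item of $E_0\cup E_1\cup E_2$ under $(p_u,q_v)$.

*Proof.* If some $E_i$ is empty, always return that index. Otherwise let $\operatorname{win}(p,q)$ be the index of the set containing the cheapest item.

Normalize all vectors to vanish at $l$; this does not affect winners. Let $q_B$ be the pointwise **minimum** of the vectors in $B$. Then $p_u\le p_A$ and $q_B\le q_v$, with equality on $J$. In particular, replacing $p_u$ by $p_A$, or $q_v$ by $q_B$, does not change costs in $E_1\cup E_2$.

Store two structures from Lemma 3.

- With $A$, store a test $\tau_A$ for the family $(q_v)$. Each item becomes an option at position $y$ of weight $p_A(x)+D$.
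- With $B$, store a test $\tau_B$ for the family $(p_u)$ together with its apexes. Each item becomes an option at position $x$ of weight $D+q_B(y)$.

Lemma 3 allows arbitrary weights, so $q_B$ needs no unimodality property. Each class also stores its label.

Return $\tau_A(B)$ if it is nonzero, and return $\tau_B(A)$ otherwise.

Suppose $\tau_A(B)=i\ne0$. Replacing $p_u$ by $p_A$ can only raise costs in $E_0$. So $\operatorname{win}(p_u,q_v)=i$ would imply $\operatorname{win}(p_A,q_v)=i$, contrary to Lemma 3.

Now suppose $\tau_A(B)=0$. The test sees only the label, so $\operatorname{win}(p_A,q_{v'})\ne0$ for **every** $v'\in B$. Each item has the same cost under $(p_A,q_B)$ as under $(p_A,q_{v'})$ for some $v'\in B$. So no item of $E_0$ beats all of $E_1\cup E_2$ under $(p_A,q_B)$. That is,

$$\operatorname{win}(p_A,q_B)\ne0. \tag{2}$$

If $\tau_B(A)=i\ne0$, then $\operatorname{win}(p_A,q_B)\ne i$, so by (2) it equals $3-i$. Thus the best item of $E_{3-i}$ beats all of $E_i$. This comparison is the same under $(p_u,q_v)$.

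If $\tau_B(A)=0$, then $\operatorname{win}(p_u,q_B)\ne0$. Replacing $q_B$ by $q_v$ can only raise costs in $E_0$, so $\operatorname{win}(p_u,q_v)\ne0$. ∎

### 2.4 Two searches

Each member $f$ stores $f(1)$ and its class at the root. Each class stores pointers to its classes at the children, and the differences $f(m)-f(l)$ and $f(r)-f(l)$. While descending the tree, we can therefore maintain the classes of $u,v$ and the endpoint values of $p_u,q_v$ in constant time per step.

**Proposition 5.** Suppose each item is assigned a *home* node containing both of its positions. There is an $O(N)$-word structure that, given $u,v$, visits $O(\log k)$ nodes in $O(\log k)$ time, including the home of the cheapest item under $(p_u,q_v)$.

*Proof.* Apply Lemma 4 at every internal node $J$. Let $E_1$ and $E_2$ consist of the items with homes in the subtrees of its two children. Let $E_0$ consist of the items whose homes are incomparable with $J$ in the tree. The items themselves are not stored.

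Descend level by level from the root, testing every live internal node. If some test returns $0$, pick one such node and keep only its two children. Otherwise, replace each tested node by the child its test did not eliminate. At most two nodes are live per level.

Suppose the live node $J^*$ is a proper ancestor of the cheapest item's home. That item belongs to $E_0$ at every other live internal node, so no other test returns $0$. The test at $J^*$ cannot eliminate the child leading to the home. By induction, the home is visited. ∎

**Proposition 6.** There is an $O(N)$-word structure that, given $u,v$ and a prefix or suffix $Z$ of $[1,k]$, returns $\min_{s\in Z}(p_u(s)+q_v(s))$ in $O(\log^2k)$ time.

*Proof.* By symmetry, consider $Z=[1,\rho]$. Evaluate position 1 directly. For each $s\ge2$, create the item $(s,s,0)$ with home $[s-1,s]$. At $J=[l,r]$, define $E_1,E_2$ as before, but let $E_0$ contain only the items with $s\le l$.

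Descend level by level, ignoring nodes with $l\ge\rho$.

- A live node with $l<\rho<r$ keeps both children without a test.
- Every live internal node with $r\le\rho$ is tested. If any returns $0$, the rightmost such node keeps both children, and all live nodes to its left are discarded.
- Every other surviving tested node keeps its uneliminated child.

Evaluate the item of every visited leaf, and return the minimum.

Each test involves only items in $Z$, so the cheapest item in $Z$ is never eliminated. At most one node per level has $l<\rho<r$, so the number of live nodes grows by at most two per level. Hence $O(\log^2k)$ nodes are visited. ∎

## 3. Distances to a face

Consider a strongly connected plane digraph with bounded degree, positive lengths and unique shortest paths $\pi(\cdot,\cdot)$. Let distinct **sites** $s_1,\dots,s_k$ lie in this order on the boundary of a disc whose interior avoids the graph. We use the standard crossing fact:

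**(X)** If $a,b,c,d$ are distinct sites in cyclic order, every connected subgraph containing $a,c$ meets every connected subgraph containing $b,d$.

Put $p_u(t)=d(u,s_t)$. Let $e_w(t)$ be the first arc of $\pi(w,s_t)$, or a special symbol if $w=s_t$. A vertex $w$ **splits** a node $J$ if $e_w$ is not constant on $J$. The **apex** of $u$ at $J$ is the last vertex common to all paths $\pi(u,s_t)$, $t\in J$. It splits $J$.

**Lemma 7.**

1. The vectors $p_u$, over all vertices $u$, form a unimodal family.
2. Each sequence $e_w$ changes value $O(1)$ times. Hence $w$ splits $O(1)$ nodes per depth.
3. For any vertex set $U$, grouping by apex gives a class system with apexes. If all apexes lie in a set $\Omega$, there are $O(|\Omega|)$ classes per depth.

The same statements hold for distances from the sites, with all arcs reversed.

*Proof.* (1) Put $g=p_u-p_{u'}$ and take $t_1,t_2,t_3,t_4$ in cyclic order. By (X), some $\pi(u,s_t)$ with $t\in\{t_1,t_3\}$ meets some $\pi(u',s_{t'})$ with $t'\in\{t_2,t_4\}$. Exchanging suffixes gives $g(t')\le g(t)$. This rules out the forbidden inequality.

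(2) Shortest paths leaving $w$ by different arcs are disjoint after $w$. By (X), $e_w$ has no subsequence $e,e',e,e'$ with $e\ne e'$. Thus each ordered change $e\to e'$ occurs at most once, and there are $O(1)$ symbols.

(3) If $a$ is the apex of $u$ at $J$, then $p_u\le d(u,a)+p_a$ everywhere, with equality on $J$. So $p_a$ serves as the apex vector. At a child of $J$, the apex of $u$ equals the apex of $a$, so the partitions are nested as required. The count follows from (2). ∎

## 4. The oracle

### 4.1 Reduction to one separator path

Apply the standard preliminary reductions.

- Remove negative lengths using vertex potentials [13], and discard loops and redundant parallel arcs.
- Add every missing reverse arc, with length greater than the sum of all existing lengths. An answer that large means "unreachable".
- Replace high-degree vertices by paths of zero-length edges, respecting the embedding.
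- Treat connected components separately.

We obtain connected plane graphs of bounded degree and total size $O(n)$, in which every edge has a nonnegative length in each direction. Symmetric lengths remain symmetric.

**Proposition 8.** Let $K$ be such a graph on $n$ vertices, and let $C$ be a shortest directed path in $K$. There is a structure of size $O(n\log^2n)$ that, given $u,v$, returns in $O(\log^3n)$ time a value at least $d_K(u,v)$. The value equals $d_K(u,v)$ if every shortest $u$-to-$v$ path meets $C$. For symmetric lengths, the bounds are $O(n\log n)$ and $O(\log n)$. The structure can be built in polynomial time.

*Proof of Theorem 1 from Proposition 8.* Every rooted spanning tree of a connected planar graph has two root paths whose removal leaves components with at most $2/3$ of the vertices, and they can be found in polynomial time [10, proof of Lemma 2]. Apply this to a shortest-path out-tree.

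Build Proposition 8 for the first path, and delete that path. The remainder of the second path, if nonempty, is a shortest path in one remaining component. Build Proposition 8 there, and delete it too. Recurse on all components.

The recursion has depth $O(\log n)$, and graphs at the same depth are vertex-disjoint. A query takes the minimum answer over the $O(\log n)$ recursion graphs containing both $u$ and $v$.

No answer is too small. In the deepest recursion graph that preserves the distance from $u$ to $v$, every shortest path meets the deleted path. The answer there is exact. Both bounds of Proposition 8 are multiplied by $O(\log n)$. ∎

The rest of the paper proves Proposition 8. If $C$ is a single vertex, store all distances to and from it. Otherwise write

$$C=(c_k\to c_{k-1}\to\dots\to c_1),\qquad k\ge2.$$

Note that indices **decrease** along $C$.

### 4.2 Opening the path

Enclose $C$ in a thin disc. Put new vertices, the sites, on its boundary in the cyclic order

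$$L_1,\dots,L_k,R_k,\dots,R_1.$$

Reattach each edge at $c_i$ that is not on $C$ to $L_i$ or $R_i$, according to its side. At the two ends of $C$, use $L_i$. Add zero-length edges $c_iL_i$ and $c_iR_i$. Join consecutive sites along the boundary by edges longer than the total length of $K$. All new edges are bidirectional.

Call the resulting plane graph $\Gamma$, and let $H=\Gamma-\{c_1,\dots,c_k\}$. The graph $H$ is strongly connected and avoids the interior of the disc. Represent a query vertex $c_i$ by $L_i$. Then all query vertices lie in $H$, and $\Gamma$ preserves the distances of $K$.

The vertices $c_i,L_i,R_i$ have **index** $i$. The edges of $C$, together with the edges $c_iL_i$ and $c_iR_i$, form the **inner tree**.

Number the arcs of $\Gamma$, starting with those of the inner tree. Add $\varepsilon2^j$ to the length of arc $j$, where $\varepsilon$ is a positive infinitesimal. Lengths are now positive, and shortest paths are unique in every subgraph. Write $d,\pi$ for distances and shortest paths in $\Gamma$, and $d_H,\pi_H$ for those in $H$.

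**(M)** The shortest path from a vertex of index $j$ to a vertex of index $i<j$ lies in the inner tree, and so contains $c_j,\dots,c_i$. For symmetric lengths, this also holds when $i>j$.

Indeed, the inner-tree path is shortest before perturbation. Any other simple path uses an arc outside the inner tree and therefore has a larger perturbation.

### 4.3 The main search

Do the following for each of the four choices $S,T\in\{L,R\}$. Define

$$p_u(x)=d_H(u,S_x),\qquad q_v(y)=d_H(T_y,v).$$

By Lemma 7, these families are unimodal and have class systems with apexes, of size $O(n\log n)$.

For all $x,y$, create the item $(x,y,d(S_x,T_y))$. To define its home, descend from the root as long as some child contains every index occurring on $\pi(S_x,T_y)$. Build Proposition 5.

A query runs this search. At each visited node $J=[l,r]$, and for each $t\in\{l,m,r\}$ (only $l,r$ at a leaf), it forms the candidate

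$$
\min_{x\in J}\bigl(p_u(x)+d(S_x,c_t)\bigr)+\min_{y\in J}\bigl(d(c_t,T_y)+q_v(y)\bigr). \tag{3}
$$

The first minimum is $p_u(l)$ plus a number depending only on $t$ and the class of $u$, which we store. The second is analogous. So (3) takes constant time, and it is at least $d(u,v)$.

Suppose every shortest $u$-to-$v$ path in $K$ meets $C$. Then $\pi(u,v)$ contains a site. Splitting it at its first and last sites shows that, for some choice of $S,T$, an item has cost $d(u,v)$. No item costs less. By uniqueness, the cheapest item $(x,y)$ for that choice satisfies

$$\pi(u,v)=\pi_H(u,S_x)\cdot\pi(S_x,T_y)\cdot\pi_H(T_y,v). \tag{4}$$

Its home $J$ is visited. If $J$ is a leaf, or if $\pi(S_x,T_y)$ contains a vertex of index $m$, then some candidate (3) is exact up to an infinitesimal.

Otherwise, by the definition of the home, $\pi(S_x,T_y)$ has indices in both $[l,m)$ and $(m,r]$, and no others. By (M), all the low indices precede all the high ones. We say that the path **jumps at $J$**.

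For symmetric lengths, (M) rules out jumps. In that case the structure is complete, with $O(n\log n)$ space and $O(\log n)$ query time.

### 4.4 Accounting for jumps

Let $W_J$ consist of the sites with index in $J$, together with the vertices of $H$ that split $J$ for any of the four families of distances to or from the $L$- or $R$-sites. By Lemma 7,

$$\sum_{J\text{ of a given depth}}|W_J|=O(n). \tag{5}$$

For an internal node $J$, define:

- $\alpha$, the sites with index in $[l,m)$;
- $\beta$, the sites with index in $(m,r]$;
- $\Gamma_1$, the subgraph induced by $V(H)\cup\{c_i:l\le i<m\}$;
- $\Gamma_2$, the subgraph induced by $V(H)\cup\{c_i:m<i\le r\}$.

Call $(a,b)$ a **jump pair** if $\pi(a,b)$ contains a vertex $z\in\beta$ such that $\pi(a,z)$ lies in $\Gamma_1$ and meets $\alpha$, while $\pi(z,b)$ lies in $\Gamma_2$.

**Proposition 9.** For each internal node $J$, there is a structure of size $O(|W_J|\log n)$ that, given $a,b\in W_J$, returns in $O(\log^2n)$ time a value at least $d(a,b)$. The value is exact for jump pairs.

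We prove this in Section 5. To use it, let $a,b\in W_J$ be the apexes of $u,v$ at a visited internal node $J$. Form the additional candidate

$$d_H(u,a)+(\text{answer for }a,b)+d_H(b,v). \tag{6}$$

Here $d_H(u,a)=p_u(l)-p_a(l)$, and the class of $u$ stores $a$ and $p_a(l)$. The last term is analogous. Candidate (6) is never too small.

Suppose the path (4) jumps at $J$. Then $a$ lies on its first part and $b$ on its last part. Let $z$ be the first vertex of index above $m$ on its middle part. Every neighbor of $c_i$ has index at least $i-1$, and index $m$ does not occur on that part. So $z$ is a site, and $z\in\beta$. Since low indices precede high ones, $\pi(a,z)$ lies in $\Gamma_1$ and contains $S_x\in\alpha$, while $\pi(z,b)$ lies in $\Gamma_2$. Thus $(a,b)$ is a jump pair and (6) is exact.

Return the minimum of all candidates. By (5), the jump structures take $O(n\log^2n)$ space in total. A query uses $O(\log n)$ of them and takes $O(\log^3n)$ time.

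**Construction and perturbations.** All objects here and in Section 5 can be computed directly from their definitions, using polynomially many additions and comparisons. The coefficients of $\varepsilon$ have $O(n)$ bits.

During a query, navigation depends only on pointers, ranks and positions. Stored lengths are used only to form candidate values and take their minimum. We can therefore delete the infinitesimal parts after construction. Every stored number then takes $O(1)$ words, and the output is the unperturbed value of the minimum.

This proves Proposition 8, given Proposition 9.

## 5. The jump structure

Fix $J$. Write $W=W_J$, and write $d_i,\pi_i$ for distances and shortest paths in $\Gamma_i$. A path in $\Gamma_1$ can leave or re-enter $H$ only at $\alpha$. A path in $\Gamma_2$ can do so only at $\beta$.

Call the elements of $\alpha$ **rows** and those of $\beta$ **columns**, ordered as follows:

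$$
\alpha:\ L_{m-1},\dots,L_l,R_l,\dots,R_{m-1};\qquad
\beta:\ L_{m+1},\dots,L_r,R_r,\dots,R_{m+1}.
$$

Around the disc, the columns appear in increasing order, followed by the rows in decreasing order. Put $M(i,z)=d_H(i,z)$. By (X) and an exchange of suffixes, $M$ is Monge:

$$M(i,z)+M(i',z')\le M(i,z')+M(i',z)\qquad(i\le i',\ z\le z'). \tag{7}$$

The graph $\Gamma_1$ avoids the interior of the part of the disc with indices above $m$. Likewise, $\Gamma_2$ avoids the interior of the part below $m$. Hence Lemma 7 applies to $\Gamma_1$ with sites $\beta$, and to $\Gamma_2$ with sites $\alpha$.

These two families have different sets of positions. We transfer the second to the columns by a Legendre-type transform. For $z\in\beta$, define

$$
P_a(z)=d_1(a,z),\qquad Q_b(z)=\max_{i\in\alpha}\bigl(d_2(i,b)-M(i,z)\bigr).
$$

We will apply Proposition 6 to $(P_a)_{a\in W}$ and $(Q_b)_{b\in W}$.

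### 5.1 A formula for the distance

Call a column $z$ **good for $a$** if $\pi_1(a,z)$ meets $\alpha$.

**Lemma 10.** The good columns form the union of a prefix and a suffix of $\beta$. Moreover,

$$\min_{z\text{ good for }a}\bigl(P_a(z)+Q_b(z)\bigr)\ge d(a,b),$$

with equality for jump pairs.

*Proof.* Let $z$ be good, and let $i$ be the last row on $\pi_1(a,z)$. The subpath from $i$ to $z$ lies in $H$.

Suppose $z'<z<z''$, with neither $z'$ nor $z''$ good. Their paths from $a$ lie in $H$ and avoid $\alpha$. By (X), one of them meets the subpath from $i$ to $z$, at some vertex $w$. Then the unique path $\pi_1(a,w)$ both contains $i$ and avoids $\alpha$, which is impossible. This proves the first statement.

Next, $P_a(z)=d_1(a,i)+M(i,z)$, so

$$P_a(z)+Q_b(z)\ge d_1(a,i)+d_2(i,b)\ge d(a,b).$$

Finally, the triangle inequality gives $Q_b(z)\le d_2(z,b)$ for every column. The column witnessing a jump pair is good and satisfies $d_1(a,z)+d_2(z,b)=d(a,b)$. ∎

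### 5.2 The transform preserves unimodality

**Lemma 11.** The family $(Q_b)$ is unimodal.

*Proof.* Put $g=Q_b-Q_{b'}$ and $F(i)=d_2(i,b)-d_2(i,b')$. Suppose four increasing columns alternate between *high* and *low*, where both high values of $g$ exceed both low values.

At each high column choose a maximizing row for $Q_b$. At each low column choose a maximizing row for $Q_{b'}$. The row $i$ chosen at $z$ satisfies $F(i)\ge g(z)$ if $z$ is high, and $F(i)\le g(z)$ if $z$ is low.

We claim that the four chosen rows strictly increase. Take two consecutive columns $z<z'$ among the four, with rows $i,i'$. By exchanging $b$ and $b'$ if necessary, assume that $z$ is high. Then

$$
\begin{aligned}
Q_b(z')&\ge Q_b(z)+M(i,z)-M(i,z'),\\
Q_{b'}(z)&\ge Q_{b'}(z')+M(i',z')-M(i',z).
\end{aligned}
$$

If $i'\le i$, adding these inequalities and applying (7) gives $g(z')\ge g(z)$, a contradiction. This proves the claim.

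The four rows now show that $F$ is not unimodal, contradicting Lemma 7. ∎

### 5.3 Few forks

A **fork** of a rooted tree is a vertex with at least two children. For each $x\in W$, consider the following three shortest-path trees, each rooted at $x$:

$$
T_x=\bigcup_{s\text{ a site with index in }J}\pi_H(x,s),\qquad
\bigcup_{z\in\beta}\pi_1(x,z),\qquad
\bigcup_{i\in\alpha}\pi_2(i,x).
$$

Let $\Omega$ consist of $W$ and all forks of all these trees.

**Lemma 12.** $|\Omega|=O(|W|)$.

*Proof.* We first show that $T_x$ has at most two forks outside $W$.

Let $w\notin W$ be a fork. Since $w$ does not split $J$, all its shortest paths in $H$ to $L$-sites of $J$ start with one arc. All those to $R$-sites also start with one arc. So $w$ has exactly two child subtrees. The sites of $J$ in one are all $L$-sites, and those in the other are all $R$-sites. Consequently, no such fork is a descendant of another.

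Three such forks would thus have disjoint subtrees, each containing an $L$-site and an $R$-site. Choose one $L$-site from each, and take the subtree containing the middle one. This subtree joins the middle $L$-site to an $R$-site. The rest of $T_x$ joins the other two $L$-sites. This contradicts (X).

Now let $w\in V(H)\setminus W$ be a fork of a tree of the second kind, rooted at $a$. Take two of its paths that diverge at $w$. Let $x\in W$ be the last row before $w$ on their common prefix, or $a$ if there is none. Follow each path from $x$ until its next row or its end. Both subpaths lie in $H$, end at sites with index in $J$, and diverge at $w$. So $w$ is a fork of $T_x$ and has already been counted. There are only $O(|J|)$ vertices in $\Gamma_1-H$.

Trees of the third kind are handled by the same argument, with arcs reversed and $\alpha,\beta$ exchanged. ∎

Build the interval tree on the columns. An apex of $a\in W$ in $\Gamma_1$ is either a column or a fork of its tree, so it lies in $\Omega$. By Lemmas 7 and 12, $(P_a)_{a\in W}$ has a class system with apexes of size $O(|W|\log n)$.

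### 5.4 The transform has few patterns

**Lemma 13.** At each depth of the interval tree on $\beta$, the vectors $(Q_b)_{b\in W}$ have $O(|W|)$ distinct patterns, summed over the nodes of that depth.

*Proof.* Call a pattern on a node $I$ **trivial** if it is the pattern of $-M(i,\cdot)$ for some row $i$. Apply Lemma 7 in $H$, with sites $\beta$ and $U=\alpha$. Every apex is a column or a fork of some $T_i$, so it lies in $\Omega$. Hence there are $O(|W|)$ trivial patterns per depth. We will charge the other patterns to vertices of $\Omega$.

**Step 1: locating the maximizing rows.** Fix any vertex $w$ of $\Gamma_2$, and put

$$h_z(i)=d_2(i,w)-M(i,z),\qquad\text{so that}\qquad Q_w(z)=\max_i h_z(i).$$

Call row $i$ **indirect** for $w$ if $\pi_2(i,w)$ meets $\beta$. In that case let $\zeta(i)$ be the first column on the path; the prefix up to $\zeta(i)$ lies in $H$. Otherwise call $i$ **direct**; then the whole path lies in $H$. We need four facts.

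*(a) The direct rows form an interval.* Suppose an indirect row $i$ lies between two direct rows. By (X), its path up to $\zeta(i)$ meets one of their paths to $w$. By uniqueness, the two paths coincide from there on. Thus the direct path contains $\zeta(i)$, a contradiction.

*(b) The function $\zeta$ is nondecreasing.* If $i<i'$ and $\zeta(i)>\zeta(i')$, the two prefixes meet by (X). The paths coincide from there on, so their first columns agree, a contradiction.

*(c) Let $i$ be indirect. Then $h_z(i')\le h_z(i)$ if $i'<i$ and $\zeta(i)\le z$, or if $i'>i$ and $\zeta(i)\ge z$.* Routing $i'$ through $\zeta(i)$ and then applying (7) gives

$$d_2(i',w)-d_2(i,w)\le M(i',\zeta(i))-M(i,\zeta(i))\le M(i',z)-M(i,z).$$

*(d) On the interval of direct rows, $h_z$ attains its maximum at an endpoint.* For an interior row $i$, (X) shows that $\pi_H(i,z)$ meets $\pi_H(i',w)$ for one of the two endpoints $i'$. Exchanging suffixes gives $h_z(i)\le h_z(i')$.

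**Step 2: gaps.** Number the rows $1,\dots,|\alpha|$, and list the indirect ones as $i_1<\dots<i_t$. Add sentinels $i_0=0$ and $i_{t+1}=|\alpha|+1$, with $\zeta$-values $-\infty$ and $+\infty$. A **gap** of $w$ is a pair $(i_j,i_{j+1})$. It **meets** a node $I=[z_1,z_2]$ if

$$\zeta(i_j)<z_2\quad\text{and}\quad\zeta(i_{j+1})>z_1.$$

We claim that, at a fixed depth, a gap meets at most five nodes on which $Q_w$ has a nontrivial pattern.

At most two of the nodes it meets are not contained in $[\zeta(i_j),\zeta(i_{j+1})]$, because each such node has an endpoint of this range in its interior. Within the range, (c) and (d) show that $Q_w$ is the maximum over at most four fixed rows: the non-sentinel rows among $i_j,i_j+1,i_{j+1}-1,i_{j+1}$. By (7), the smallest maximizer among these rows is nondecreasing in $z$. It therefore changes at no more than three steps. Any node in the range that contains none of these steps has a trivial pattern. This proves the claim.

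**Step 3: marked gaps.** Mark a gap of $w$ if any of the following holds:

1. it has a sentinel endpoint or contains a direct row;
2. the paths from its two endpoints to $w$ have different last arcs;
3. exactly one of its endpoints $i$ has $\zeta(i)=w$.

There are at most three gaps of type 1, by (a). There are $O(1)$ of type 2, by Lemma 7(2). There are at most two of type 3, by (b). So every vertex has $O(1)$ marked gaps.

**Step 4: charging.** We show that, for every $b\in W$ and every node $I=[z_1,z_2]$, there is a vertex $w\in\Omega$ such that $Q_w$ and $Q_b$ have the same pattern on $I$ and a marked gap of $w$ meets $I$.

Start with $w=b$. Among its indirect rows and sentinels, let $i^-$ be the last with $\zeta(i^-)\le z_1$, and let $i^+$ be the first with $\zeta(i^+)\ge z_2$. Call $[i^-,i^+]$ the **window**. The gaps meeting $I$ are exactly those inside the window. By (c), $Q_w$ on $I$ is the maximum over the rows of the window.

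If one of these gaps is marked, stop. Otherwise, the window contains only indirect rows, and their paths to $w$ share a last arc $(w',w)$. Moreover, $\zeta(i)=w$ holds for all of these rows or for none. Since $\zeta(i^-)<\zeta(i^+)$, it holds for none.

These rows are therefore indirect for $w'$ as well, with the same $\zeta$-values. By (b), $w'$ has the same window. On that window, $d_2(\cdot,w)-d_2(\cdot,w')$ is constant. Hence $Q_{w'}$ and $Q_w$ have the same pattern on $I$. Replace $w$ by $w'$ and repeat. The process terminates, because each step shortens $\pi_2(i^-,w)$.

If no step was taken, then $w=b\in\Omega$. Otherwise the window still contains only indirect rows, so the final marked gap has type 2 or 3. For type 2, $w$ is a fork of $\bigcup_i\pi_2(i,b)$, since all paths from the window to $b$ pass through $w$. For type 3, $w\in\beta$. In both cases $w\in\Omega$.

By Steps 2 and 3, each vertex of $\Omega$ accounts for $O(1)$ nontrivial patterns per depth. Lemma 12 completes the proof. ∎

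### 5.5 Proof of Proposition 9

The family $(P_a)_{a\in W}$ is unimodal and has a class system with apexes of size $O(|W|\log n)$. By Lemmas 11 and 13, $(Q_b)_{b\in W}$ is unimodal, and grouping by pattern gives it a class system of size $O(|W|\log n)$. Proposition 6 requires apexes only for the first family, so it applies.

For each $a\in W$, store the endpoints of its good prefix and good suffix. Given $a,b$, make one prefix query and one suffix query, and return the smaller value. An empty range contributes $+\infty$. This takes $O(\log^2n)$ time and is correct by Lemma 10. ∎

This completes the proofs of Proposition 8 and Theorem 1.
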